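\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1}}

\title{The knot filtration and two or infinitely many closed orbits on almost every energy level}
\author{Claude}
\date{Autonomous unpublished manuscript}

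\begin{document}
\maketitle

\begin{abstract}
Let $H$ be any smooth function on $\R^4$. We prove that, for almost every $s$, each compact component of $H^{-1}(s)$ carries either exactly two or infinitely many simple closed orbits. In the first case both orbits are irrationally elliptic and the component is a rational homology sphere. This answers a question of Prasad, and extends the dichotomy conjectured by Hofer, Wysocki, and Zehnder beyond hypersurfaces of contact type. No nondegeneracy is assumed. The proof transfers the knot filtration of embedded contact homology, and its comparison with action through a Weyl law, to slices of closed holomorphic curves in $\CP^2$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the number of closed orbits of an arbitrary smooth Hamiltonian on $\R^4$. We show that on almost every compact energy surface this number is two or infinite.

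Our method comes from the knot filtration on embedded contact homology (ECH), introduced by Hutchings \cite{HuMAC} and developed by Weiler \cite{weiler} and by Nelson and Weiler \cite{NW}. Those papers combine two facts. First, linking with a closed orbit is monotone along holomorphic curves, provided that the rotation number is used as the linking of the orbit with itself. Second, the Weyl law \cite{CGHR} relates this linking to action. ECH is not defined on a general energy surface. We show that both facts nevertheless survive, and we apply them to all the closed orbits at once.

\subsection{Overview of almost existence}

Let $\Omega=d\lambda$ be the standard symplectic form on $\R^4$. The Hamiltonian vector field $X$ of $H$ is defined by $\iota_X\Omega=-dH$. The \emph{action} of a loop $\gamma$ is $\A(\gamma)=\int_\gamma\lambda$. A closed orbit is \emph{irrationally elliptic} if its linearized return map has eigenvalues $e^{\pm2\pi ic}$ with $c\notin\Q$.

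Hofer and Zehnder \cite{HZ} and Struwe \cite{struwe} proved that almost every compact level of $H$ carries a closed orbit. Prasad \cite[Thm.~3]{prasad} raised the number to two, which is sharp for irrational ellipsoids. He obtained infinitely many under the additional hypothesis that, on almost every level, each closed orbit is hyperbolic or Moser stable \cite[Thm.~4]{prasad}. He then asked whether, for \emph{every} smooth $H$, almost every compact level has two or infinitely many closed orbits \cite[\S1.3]{prasad}.

\subsection{Two or infinity on almost every level}

The answer is yes, once the question is read one component at a time. This reading is forced, since a level can consist of two ellipsoids.

\begin{theorem}\label{thm:main}
Let $H:\R^4\to\R$ be smooth. For almost every $s$, each compact connected component $Y$ of $H^{-1}(s)$ satisfies one of the following.
\begin{enumerate}[\em (i)]
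\item $Y$ carries infinitely many simple closed orbits.
\item $Y$ carries exactly two simple closed orbits, both are irrationally elliptic, and $b_1(Y)=0$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For almost every $s$, a compact component of $H^{-1}(s)$ carries infinitely many simple closed orbits as soon as it has positive first Betti number, or a hyperbolic orbit, or an orbit with a degenerate iterate.
\end{corollary}

\begin{remark}
A hypersurface of contact type lies in a family of levels with the same orbit structure. Theorem \ref{thm:main} therefore contains the dichotomy for such hypersurfaces in $\R^4$, which is due to Cristofaro-Gardiner, Hryniewicz, Hutchings, and Liu \cite{CGHHL}. The proof uses $H$ only near $Y$. It thus also applies to $T^*T^2$, whose compact subsets embed in $\R^4$ after rescaling. We obtain no growth rate in case (i), and we do not construct a surface of section.
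\end{remark}

We now outline the proof, which studies a level with finitely many closed orbits.

\subsubsection*{\S\ref{s:reduction}: The reduction}
The knot filtrations of the orbits define a linear map $\F$ on the relative homology of their exterior. We state three propositions about $\F$ and deduce the theorem from them.

\subsubsection*{\S\ref{s:models}--\ref{s:slices}: Slices of holomorphic curves}
We modify $H$ very near each orbit so that the flow there becomes a rigid rotation. We then stretch the almost complex structure across a band of levels. Most slices of a closed holomorphic curve are close to closed orbits, and $\F$ is monotone along the curve. We need no limiting holomorphic curves, and no control of the remaining slices beyond the energy they cost.

\subsubsection*{\S\ref{s:action}: Action and linking}
A ball packing argument plays the role of the Weyl law. It shows that classes with nonnegative linking have nonnegative action.

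\subsubsection*{\S\ref{s:curves}: Curves of high degree and of degree one}
A curve of degree $d$ can be forced to make about $d^2/2$ nontrivial steps, while its total linking is $O(d)$ and its genus is $O(d^2)$. This produces classes of bounded Thurston norm with very small nonzero linking, and hence a pair of orbits that links no other orbit. Lines then show that no other orbit exists.

\subsubsection*{Related results}
The dichotomy was proved for strictly convex levels, and for generic star-shaped ones, by Hofer, Wysocki, and Zehnder \cite{HWZ98,HWZ03}. For Reeb flows it was proved in the nondegenerate case in \cite{CGHP,CDR}, and for torsion contact structures in \cite{CGHHL}. Flows with two Reeb orbits are described in \cite{two}, and \cite{survey} is a recent survey. These proofs pass through surfaces of section or broken books. From \cite{CGHP,CGHHL} we borrow the idea that a long chain of curves contains one of small action and small genus.

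Stretching a band of levels is the adiabatic degeneration of Fish and Hofer \cite{FH}, and the length estimate in Lemma \ref{lem:far} is a form of their area bound \cite{feral}. Placing about $d^2$ point constraints on distinct levels is due to Prasad \cite{prasad}. Replacing the Weyl law by point constraints in balls follows Hutchings \cite{alt}, who also combined it with inflation to bound intersection numbers of Reeb orbits \cite{frequent}. The relation between action and linking for generic Reeb flows is studied in \cite{BHS}.

\section{From linking to the number of closed orbits}\label{s:reduction}

In \S\ref{ss:level} we select one level, and in \S\ref{ss:filtration} we define its knot filtration. In \S\ref{ss:proof} we prove Theorem \ref{thm:main}, taking three propositions from later sections for granted.

\subsection{Choosing a level}\label{ss:level}

\begin{lemma}\label{lem:sard}
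For almost every $s$, no nonempty collection of closed orbits in $H^{-1}(s)$ with positive rational weights has total action zero.
\end{lemma}

\begin{proof}
Fix weights $b_j$ and closed orbits $\gamma_j$ on one regular level. Choose a hypersurface transverse to each $\gamma_j$, with coordinates $(s,\zeta_j)$, where $s=H$. Let $G_j(s,\zeta_j)$ be the action of the loop that follows the flow until its first return and then closes up along a segment. Where the trajectory is closed, the first variation formula shows that $\partial_{\zeta_j}G_j=0$ and that $\partial_sG_j$ is the period. Hence $\{\sum b_jG_j=0\}$ is locally a smooth hypersurface. The nearby collections of closed orbits with total action zero are critical points of the function $s$ on it. Sard's theorem applies, and countably many such charts and weights suffice.
\end{proof}

The compact components of regular levels fall into countably many smooth families $Y_s$. Fix one family. The set of $s$ for which $Y_s$ has at least $r$ simple closed orbits is $\sigma$-compact, so the set where it has exactly $r$ is Borel. This set is covered by countably many closed sets, on each of which the return maps of $r$ fixed disjoint tubes all have a fixed point in a closed disk. These fixed points are unique, and so depend continuously on $s$.

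Suppose that Theorem \ref{thm:main} fails. Then there is a compact set $S$ of positive measure such that, for $s\in S$:
\begin{itemize}
\item $Y_s$ has exactly $r$ simple closed orbits $\gamma_1(s),\dots,\gamma_r(s)$, continuous in $s$;
\item the conclusion of Lemma \ref{lem:sard} holds;
\item alternative (ii) of the theorem fails.
\end{itemize}
To \emph{shrink} $S$ is to replace it by a compact subset of positive measure. After the shrinking in \S\ref{ss:normal}, we pick a point of $S$ all of whose neighborhoods meet $S$ in positive measure, and call it $0$. We will show that (ii) holds for $Y=Y_0$, which is a contradiction.

After rescaling, we regard $Y$ as a subset of $B^4(1)=\CP^2\setminus L_\infty$, where lines have area $1$.

\subsection{The knot filtration}\label{ss:filtration}

Orient $Y$ as the boundary of $\{H\le0\}$. Write $\gamma_j=\gamma_j(0)$ and $A_j=\A(\gamma_j)\ne0$. In \S\ref{ss:normal} we fix disjoint solid tori $U_j\supset\gamma_j$, with a longitudinal angle $\vartheta$ and a meridional angle $\theta$, both in $\R/\Z$. Let $c_j$ be the rotation number of $\gamma_j$ in these coordinates.

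Call $\gamma_j$ \emph{active} if it has a positive coefficient in some nonnegative combination of the orbits that vanishes in $H_1(Y;\R)$. Let $M$ be the closure of the complement of the active $U_j$, and put $T_j=\partial U_j$. For $z\in H_2(M,\partial M;\R)$, let $\partial_jz$ be the part of $\partial z$ on $T_j$. For active $j$ define
\[
m_j(z)=\int_{\partial_jz}d\vartheta,\qquad \F_j(z)=c_j\,m_j(z)-\int_{\partial_jz}d\theta,
\]
and put $\F=(\F_j)_j$ and $\A(z)=\sum_jm_j(z)A_j$. If $Y$ is a homology sphere and the framings are Seifert framings, then
\[
\F_j(z)=m_jc_j+\sum_{i\ne j}m_i\operatorname{lk}(\gamma_i,\gamma_j).
\]
This is the knot filtration of \cite{HuMAC,NW}.

The vectors $m(z)$ are exactly the nullhomologous combinations of active orbits. So there is a class $z^0$ with all $m_j(z^0)>0$. The classes with $m(z)=0$ come from $H_2(Y;\R)$, and for them $\F_j$ is the intersection number with $\gamma_j$. Boundaries of relative classes have intersection number zero in $\partial M$:
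\begin{equation}\label{eq:isotropy}
\sum_j\partial_jz\cdot\partial_jz'=0,\qquad\text{that is,}\qquad\sum_jm_j(z)\F_j(z')=\sum_jm_j(z')\F_j(z).
\end{equation}

For a compact surface $P$, let $\chi_-(P)$ be the sum of $\max(0,-\chi)$ over its components. The \emph{Thurston norm} $\|z\|$ of an integral class is the least $\chi_-$ of an embedded representative. It extends to a seminorm whose null space is spanned by embedded connected surfaces with $\chi\ge0$ \cite[Thm.~1]{thurston}. By Gabai \cite[Cor.~6.18]{gabai}, $\|z\|\le\chi_-(P)$ for every continuous map $(P,\partial P)\to(M,\partial M)$ of an oriented surface that represents $z$.

\begin{proposition}\label{prop:action}
\begin{enumerate}[\em (i)]
\item There is a class $z^*$ with $\F_j(z^*)>0$ for all active $j$.
\item If $\F_j(z)\ge0$ for all active $j$, then $\A(z)\ge0$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:small}
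There are integral classes $z_d$ with $\|z_d\|$ bounded, $\F(z_d)\neq0$, and $\F(z_d)\to0$.
\end{proposition}

Let $\widehat Y$ be either $Y$ or a connected double cover that is trivial over each active orbit, and let $\widehat M$ be the preimage of $M$. A \emph{splitting} of $\widehat Y$ is a partition of the lifted active orbits into two nonempty families with the following property. For every $z\in H_2(\widehat M,\partial\widehat M;\R)$ and each family $F$, the part of $\partial z$ on the tori of $F$ is itself the boundary of a class $z_F$.

\begin{proposition}\label{prop:split}
$\widehat Y$ has no splitting.
\end{proposition}

\subsection{Proof of the main theorem}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: There are exactly two active orbits.} Let $N_0$ be the group of integral classes of norm zero. The classes $z_d$ of Proposition \ref{prop:small} lie in finitely many cosets of $N_0$. Taking differences shows that $\F(N_0)$ is not discrete. Hence $\F_j(N_0)$ is not discrete for some $j$, and so $\partial_jN_0$ has rank two.

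There are thus connected surfaces $B,B'$ with $\chi\ge0$ and $\partial_jB\cdot\partial_jB'\ne0$. By \eqref{eq:isotropy}, also $\partial_iB\cdot\partial_iB'\ne0$ for some $i\neq j$. So $B$ and $B'$ are annuli from $T_j$ to $T_i$, and their boundaries span a Lagrangian plane $\Lambda\subset H_1(T_i\sqcup T_j;\R)$.

For any $z$, the class $\partial_iz+\partial_jz$ is orthogonal to $\Lambda$ by \eqref{eq:isotropy}, and hence lies in $\Lambda$. Any further active orbit would therefore give a splitting of $Y$. By Proposition \ref{prop:split} there is none.

\step{2: Both are irrationally elliptic and rationally nullhomologous.} The map $\F$ now factors through $\Lambda$, and it sends a lattice in $\Lambda$ to a nondiscrete subgroup of $\R^2$. It therefore has rank one, and its image is spanned by the positive vector $\F(z^*)$. It follows that both $\F_i$ and $\F_j$ take a nondiscrete set of values on integral classes. So $c_i$ and $c_j$ are irrational.

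If $m(z)=0$, then $\F(z)$ is orthogonal to the positive vector $m(z^0)$ by \eqref{eq:isotropy}, and so $\F(z)=0$. Thus $\gamma_i$ and $\gamma_j$ vanish in $H_1(Y;\R)$.

\step{3: The first Betti number vanishes.} Otherwise, a primitive class in $H^1(Y;\Z)$ defines a connected double cover, which is trivial over $U_i$ and $U_j$. Lift $B$ and $B'$, starting from the same lift of $T_j$. By \eqref{eq:isotropy} in $\widehat M$, the two lifts end on the same lift of $T_i$. The argument of Step 1 then gives a splitting of $\widehat Y$, contrary to Proposition \ref{prop:split}.

Hence $b_1(Y)=0$. Every orbit is then active, and (ii) holds.
\end{proof}

\section{Thickening the closed orbits}\label{s:models}

We find coordinates near each orbit in \S\ref{ss:normal}, and in \S\ref{ss:models} we make the flow near the orbit a rigid rotation. Degenerate orbits need care, because they need not depend smoothly on $s$.

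\subsection{Normal forms}\label{ss:normal}

Fix $j$. Let $\Pi_s$ be the return map of a disk transverse to $\gamma_j(s)$ in $Y_s$.

\begin{lemma}
After shrinking $S$, there are $k\in\{0,1,2\}$, a smooth family of embeddings $\iota_s$ of a $k$-disk, and a continuous map $s\mapsto y(s)$ on $S$, such that $\Pi_s\circ\iota_s-\iota_s$ vanishes to infinite order at $y(s)$ for all $s\in S$.
\end{lemma}

\begin{proof}
Start with $k=2$, with $\iota_s$ the identity, and with $y(s)$ the fixed point. Suppose the conclusion fails on a set of positive measure. After shrinking $S$, some $y$-derivative $g(s,y)$ of a component of $\Pi_s\circ\iota_s-\iota_s$, possibly of order zero, satisfies $g=0$ and $\partial_yg\ne0$ at every $(s,y(s))$. Shrink again and replace the $k$-disks by the $(k-1)$-disks $\{g=0\}$. For $k=0$ there is nothing to prove.
\end{proof}

Close up the trajectory from $\iota_s(y)$ by a cutoff. This gives a smooth family of loops $\gamma_{s,y}\subset Y_s$. For $s\in S$, they solve the equation of motion up to an error that vanishes to infinite order at $y=y(s)$.

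For fixed $y$, these loops sweep out a symplectic annulus. The symplectic neighborhood theorem gives coordinates $(E,\vartheta,\zeta)$ near it, smooth in $y$, in which
\[
\Omega=dE\wedge d\vartheta+d\rho\wedge d\theta,\qquad\zeta=\zeta_1+i\zeta_2=\sqrt{\rho/\pi}\,e^{2\pi i\theta},
\]
and $\gamma_{s,y}=\{\zeta=0,\ E=\A(\gamma_{s,y})\}$. The level $Y_s$ is a graph
\[
E=\A(\gamma_{s,y})-K_{s,y}(\vartheta,\zeta),\qquad K_{s,y}(\vartheta,0)=0.
\]
Its orbits, parametrized by $\vartheta$, solve $\theta'=\partial_\rho K$ and $\rho'=-\partial_\theta K$.

We are free to choose the framing of the annulus. After shrinking $S$, each orbit has one of the following three types, and the stated formula holds for all $s\in S$. The error terms may be differentiated once.

\begin{description}
\item[(E)] $k=0$ and $D\Pi_s$ has nonreal eigenvalues. In a Floquet frame,
\[
K_s=c(s)\rho+O(|\zeta|^3).
\]
We arrange that, on $S$, the function $c(s)$ is either a rational constant or always irrational. Then $c_j=c(0)$.

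\item[(R)] $k=0$ and $D\Pi_s$ has real eigenvalues. There is a smooth family of lines that are invariant for $s\in S$. Indeed, take an eigenline in the hyperbolic case, any line if $D\Pi_s=\pm I$, and the span of a nonzero column of $D\Pi_s\mp I$ otherwise. Choose the frame so that the linearized flow carries this line along $\theta=c_j\vartheta$, with $c_j\in\{0,\frac12\}$. Then
\[
K_s=c_j\rho+Q+O(|\zeta|^3),\qquad|Q|\le C\rho\,|\sin2\pi(\theta-c_j\vartheta)|,
\]
where $Q$ is quadratic in $\zeta$.

\item[(F)] $k\ge1$. Take $\partial\gamma_{s,y}/\partial y_1$ as the first vector of the frame. It solves the linearized equation up to a flat error. Hence $c_j=0$ and
\[
K_{s,y}=h(s,y,\vartheta)\,\zeta_2^2+O(|\zeta|^3+\mu|\zeta|),
\]
where $\mu\le C_p|y-y(s)|^p$ for every $p$.
\end{description}

From now on we use the coordinates belonging to $y=y(0)$. Since $E$ is the action, the coordinates for nearby $y$ differ from these by a $C^\infty$-small Hamiltonian diffeomorphism supported near $\gamma_j$. Put $\Gamma_j=\{\zeta=0\}$, and let $U_j=Y\cap\{|\zeta|\le2r_0\}$ for a small fixed $r_0$.

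Fix a $1$-form $\sigma$ near $Y$ with $\sigma(X)>0$, equal to $d\vartheta$ near every $U_j$. The \emph{length} of a loop $\beta$ is $\ell(\beta)=\int_\beta\sigma$. Define $\nu$ by $\iota_\nu\Omega=\sigma$. This field is transverse to $Y$, and it equals $\partial_E$ near $U_j$. Its flow identifies a neighborhood of $Y$ with a product $(-q_0,q_0)_q\times Y$. Write $\U_j=(-q_0,q_0)\times U_j$, and on $\U_j\setminus\Gamma_j$ put
\[
\alpha_j=d\theta-c_j\,d\vartheta.
\]

\subsection{Models}\label{ss:models}

\begin{lemma}\label{lem:model}
Let $0<\ve<r_0$ and $D>0$. There are $e\in(0,\ve)$, a compact set $S'\subset S\cap[-e,e]$ of positive measure, radii $\delta_j<\ve$, and a smooth function $\tH$ near $Y$, with the following properties on the zone $Z=\{|\tH|\le2e\}$.
\begin{enumerate}[\em (i)]
\item $\tH$ is $\ve$-close to $H$ in $C^1$. Outside the tubes $\{|\zeta|\le\delta_j\}$ it is $\ve$-close in $C^3$.
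\item On each \emph{rigid tube} $\{|\zeta|\le\delta_j/2\}$, $\tH$ is a function of $E+c_j\rho$.
\item Let $\beta$ be a closed orbit of $\tH$ with energy in $S'$ and $\ell(\beta)\le D/|S'|$. Then $\beta$ lies in $\U_j\cap\{|\zeta|<\ve\}$ for some $j$. If $\beta$ is not in the rigid tube, then $|\int_\beta\alpha_j|\le\ve\ell(\beta)$, and $\int_\beta\alpha_j=0$ when $c_j\in\Q$.
\end{enumerate}
\end{lemma}

We call these data an \emph{$\ve$-model}.

\begin{proof}
\textbf{Step 1: The construction.} Fix a small $e$, and let $G$ be a large integer. By the pigeonhole principle there are parameters $y_j$, one for each orbit of type (F), such that
\[
S'=\{s\in S\cap[-e,e]\ :\ |y_j(s)-y_j|\le1/G\text{ for all these }j\}
\]
has measure at least $C^{-1}G^{-2r}$. Here $C$ may depend on $e$ and $D$, but not on $G$. Put $T=D/|S'|\le CG^{2r}$.

Compose $H$ with the small Hamiltonian diffeomorphism that turns the coordinates for $y_j$ into our fixed ones. Choose a cutoff $\kappa$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Define $\tH$ by replacing $K$, in the equation for each level, with
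\[
c_j\rho+\kappa(|\zeta|/\delta_j)\,(K-c_j\rho).
\]
Then (ii) holds. So does (i), because $\partial_\zeta K(\vartheta,0)$ is small when $e$ and $1/G$ are small.

The rigid tubes are invariant. So in (iii) we may assume that $|\zeta|>\delta_j/2$ wherever $\beta$ lies in $\U_j$. We drop the index $j$.

\step{2: Type (F).} Take $\delta=G^{-20r}$. For large $G$ and $s\in S'$ we have $\mu\le\delta^2$. Suppose $\beta$ meets $\{|\zeta|\le\delta\}$. As long as $|\zeta|^2\le\delta$,
\[
|\zeta_2'|\le C\delta,\qquad|\zeta_1'|\le C(|\zeta_2|+\delta).
\]
Since $\delta T^4\to0$, the whole of $\beta$ stays in $|\zeta|\le C\delta T^2$. There we have
\[
|\theta'|\le C(\sin^22\pi\theta+\delta T^2).
\]
A full turn therefore takes time at least $C^{-1}(\delta T^2)^{-1/2}$, which exceeds $T$. So $\int_\beta\alpha=0$.

\step{3: Types (E) and (R).} With $G$, and hence $T$, now fixed, let $\delta$ tend to zero. We have $|\zeta'|\le C|\zeta|$. So an orbit $\beta$ that meets $\{|\zeta|\le\delta\}$ stays in $|\zeta|\le\delta\exp(CT)=o(1)$.

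In type (E), $|\theta'-c|\le C|c(s)-c(0)|+o(1)$. This is less than $\ve$ if $e$ was chosen small. If $c$ is rational, it is $o(1)$. The numbers $\int_\beta\alpha$ then lie in the discrete group $\Z+c\Z$, and so vanish.

In type (R), the angle $\phi=\theta-c\vartheta$ satisfies $|\phi'|\le C|\sin2\pi\phi|+o(1)$. The time it needs to change by $\frac12$ tends to infinity. Since $\int_\beta\alpha\in\frac12\Z$, this integral vanishes.

\step{4: The remaining orbits.} An orbit that misses all the tubes $\{|\zeta|\le\delta_j\}$ is an orbit of the unmodified flow. Since $s\in S$, it covers some $\gamma_j(s)$, which must have type (F). Along $\gamma_j(s)$ we have $\delta<|\zeta|\le C/G$, and so $|\theta'|\le C(\sin^22\pi\theta+1/G)$. No full turn is possible in time one, and again $\int_\beta\alpha=0$.
\end{proof}

\section{Slices of holomorphic curves}\label{s:slices}

We stretch the zone of a model in \S\ref{ss:stretch}, and show in \S\ref{ss:good} that many slices of a curve are close to closed orbits. In \S\ref{ss:pieces} we study the pieces between such slices.

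\subsection{Stretched almost complex structures}\label{ss:stretch}

Fix a model, and let $\widetilde X$ be the Hamiltonian vector field of $\tH$. On $Z$ put
\[
f=\sigma(\widetilde X)=d\tH(\nu)>0,\qquad R=\widetilde X/f,\qquad\xi=\ker\sigma\cap\ker d\tH.
\]
Then $\Omega=f^{-1}d\tH\wedge\sigma+\omega$, where $\omega$ annihilates $\nu$ and $R$. For $n\ge1$ define $J_n$ by $J_n(\nu/f)=nR$, and on $\xi$ by the Euclidean quarter turn that is positive for $\omega$. For $w\in\xi$ write $|w|^2=\omega(w,J_nw)$. An almost complex structure on $\CP^2$ is \emph{$n$-admissible} if it is tamed by $\Omega$ and equals $J_n$ on $Z$.

Choose a nondecreasing function $\psi_j(\rho)$ that vanishes near $0$ and equals $1$ outside a compact subset of the open rigid tube. Put $\tau_j=d(\psi_j\alpha_j)$. This is a Thom form for $\Gamma_j$. In the rigid tube, $\nu=\partial_E$ and $R=\partial_\vartheta+c_j\partial_\theta$. Hence $\Gamma_j\cap Z$ is holomorphic, and on $Z$
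\begin{equation}\label{eq:positive}
\tau_j=\psi_j'\,\omega\ \ge0\quad\text{on complex lines.}
\end{equation}
This inequality is the source of the monotonicity of $\F_j$.

A \emph{curve} $\cC$ is a holomorphic map to $\CP^2$ from a closed, possibly disconnected, surface, which is somewhere injective on each component. We use the following facts, valid for every tame $J$ \cite{gromov,MS}.
\begin{itemize}
\item Any $d(d+3)/2$ points lie on a curve of degree $d$.
\item A component of degree $d'$ has genus at most $(d'-1)(d'-2)/2$.
\item Curves of degree one, called \emph{lines}, are embedded spheres. Two distinct points lie on a unique line, which depends smoothly on them.
\item Isolated intersections of holomorphic curves count positively.
\end{itemize}

For a regular value $s$ of $\tH$ on $\cC$, the \emph{slice} $\cC_s$ is the preimage of $\{\tH=s\}$, oriented as the boundary of the lower part. The form $\sigma$ is positive on it. When parametrized by $\sigma$, it has velocity $R+w$ with $w\in\xi$. Along the slice, the tangent plane of $\cC$ is spanned by $\nu/f-nJ_nw$ and $n(R+w)$. Therefore
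\begin{equation}\label{eq:coarea}
\Omega|_\cC=\big(f^{-1}+n|w|^2\big)\,d\tH\wedge\sigma,\qquad\omega|_\cC=n|w|^2\,d\tH\wedge\sigma.
\end{equation}
Since $H_2(Y)\to H_2(\CP^2)$ is zero, every slice vanishes in $H_1(Y;\R)$.

\subsection{Good levels}\label{ss:good}

In the next two lemmas we consider a sequence of $\ve$-models, integers $n$, curves, and regular levels $s\in[-e,e]$, in one of two situations.
\begin{enumerate}[(a)]
\item The model is fixed, $n\to\infty$, and $s$ converges. Let $R_\infty$ be $R$ on the limiting level.
\item $\ve\to0$. Let $R_\infty$ be $X/\sigma(X)$ on $Y$.
\end{enumerate}

\begin{lemma}\label{lem:limit}
Suppose $\ell(\cC_s)\le T$ and $\int_{\cC_s}|w|^2\sigma\to0$. After passing to a subsequence, the slices consist of loops that converge in $W^{1,1}$ to closed orbits of $R_\infty$, together with loops whose total length tends to zero.
\end{lemma}

\begin{proof}
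Project to the limiting level. The loops then have velocity $R_\infty+w'$, and the total integral of $|w'|$ tends to zero. There is $\ell_0>0$ such that a loop with $\ell<\ell_0$ and $\int|w'|\le\ell$ lies in a flow box of $R_\infty$. Integrating the flow coordinate around such a loop gives $\ell\le C\int|w'|$. So the loops with $\ell<\ell_0$ have total length tending to zero. There are at most $T/\ell_0$ other loops, and Gronwall's inequality gives their convergence.
\end{proof}

\begin{lemma}\label{lem:far}
There is a constant $C_0$, independent of the model, with the following property. Suppose $\ell(\cC_s)\le T$, where $T\ge1$, and that the area of $\cC$ in the window $\{|\tH-s|\le2/n\}\subset Z$ tends to zero. Suppose also that $\cC$ has a point with $|\tH-s|\le1/n$ outside the interiors of all the $\U_j$. Then $R_\infty$ has a closed orbit of length at most $C_0T$ that is not contained in any $\U_j\cap\{|\zeta|<r_0\}$.
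\end{lemma}

\begin{proof}
Put $a=n\tH$, and use the metric $da^2+\sigma^2+|\cdot|^2$, for which $J_n$ is an isometry. Its area form on $\cC$ is $da\wedge\sigma+\omega$, and $\int\omega\to0$ over the window.

The form $\sigma$ is fixed. By Lemma \ref{lem:model}(i), we therefore have $|d\sigma|\le C(da\wedge\sigma+\omega)$ on $\cC$, with a uniform constant. By Stokes' theorem, the length $\ell(a)$ of the slices satisfies
\[
|\ell(a)-\ell(a')|\le C\Big|\int_{a'}^a\ell\Big|+C\int\omega.
\]
Gronwall's inequality gives $\ell(a)\le C_0T$ throughout the window.

Take a ball $B$ of small fixed radius about the given point, disjoint from the sets $\{|\zeta|\le r_0\}$. There $J_n$ and the metric are uniformly controlled, by Lemma \ref{lem:model}(i). The monotonicity lemma \cite{sikorav} shows that $\cC$ has area at least some fixed $c>0$ in $B$. So eventually $\int_{\cC\cap B}da\wedge\sigma\ge c/2$.

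Since the lengths are bounded, the set of $a$ for which the slice has length at least $c/8$ in $B$ has measure bounded below. By \eqref{eq:coarea} we can choose such slices with $\int|w|^2\sigma\to0$. Now apply Lemma \ref{lem:limit}.
\end{proof}

\begin{definition}\label{def:good}
A regular level $s$ is \emph{$\ve$-good} for $\cC$ if the following hold.
\begin{enumerate}[(i)]
\item The area of $\cC$ in $\{|\tH-s|\le2/n\}$ is less than $\ve$.
\item Each loop $\beta$ of $\cC_s$ lies in the interior of an active $\U_j$, and $|\A(\beta)-\ell(\beta)A_j|<\ve\ell(\beta)$. In particular, $\ell(\beta)$ is a positive integer.
\item If $c_j\in\Q$, then $\sum_{\beta\subset\U_j}|\int_\beta\psi_j\alpha_j|<\ve$.
\item If $c_j\notin\Q$, then each $\beta\subset\U_j$ avoids the support of $\tau_j$, and $|\int_\beta\psi_j\alpha_j|<\ve\ell(\beta)$.
\end{enumerate}
\end{definition}

For fixed $n$, these conditions persist under small perturbations of the curve.

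\begin{proposition}\label{prop:good}
Given $d$, $L$, and a small $\ve>0$, there is an $\ve$-model with the following property for all large $n$. For every $n$-admissible $J$ and every curve of degree $d$, each measurable subset of $S'$ of measure at least $|S'|/L$ contains an $\ve$-good level.
\end{proposition}

\begin{proof}
Let $g(s)=\int_{\cC_s}(f^{-1}+n|w|^2)\sigma$, and let $\bar g(s)$ be $n$ times the area of $\cC$ in $\{|\tH-s|\le2/n\}$. By \eqref{eq:coarea}, $\int g\le d$ and $\int\bar g\le4d$. So the given subset contains a regular level with $g+\bar g\le5dL/|S'|$. Its slice has length at most $T=C_1dL/|S'|$, where $C_1$ is independent of the model. As $n\to\infty$, both $\int|w|^2\sigma$ and the area in the window tend to zero.

Apply Lemma \ref{lem:model} with $D=\max(1,C_0)\,C_1dL$, and with a small fixed multiple of $\ve$ in place of $\ve$. Suppose that such levels fail to be good along a sequence $n\to\infty$. We may assume that they converge to a point of $S'$.

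Lemma \ref{lem:far} and Lemma \ref{lem:model}(iii) show that the slices eventually lie in the interiors of the $\U_j$. Each loop then winds positively along some $\gamma_j$. Since the slice is nullhomologous, only active orbits occur.

By Lemma \ref{lem:limit}, the loops converge to closed orbits to which Lemma \ref{lem:model}(iii) applies. This gives (ii), because $\lambda-E\,d\vartheta-\rho\,d\theta$ is exact on $\U_j$. It also gives (iii) and (iv). Indeed, $\psi_j\alpha_j(R)=0$ in the rigid tube, and for irrational $c_j$ the only closed orbits in that tube lie on $\Gamma_j$. So the levels are eventually good, which is a contradiction.
\end{proof}

\subsection{Pieces}\label{ss:pieces}

A \emph{piece} of $\cC$ is a union $P$ of components of the part of $\cC$ between two good levels. It has no closed components, since $\Omega$ is exact on $Z$. Projection to $Y$ and excision give an integral class
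\[
z_P\in H_2\Big(Y,\bigcup_{j\text{ active}}U_j\Big)\cong H_2(M,\partial M).
\]
Applying Stokes' theorem to $P\cap\U_j$, we find
\begin{equation}\label{eq:monotone}
m_j(z_P)=\int_{\partial P\cap\U_j}\sigma,\qquad\int_P\tau_j=\F_j(z_P)+\int_{\partial P\cap\U_j}\psi_j\alpha_j.
\end{equation}
The same formulas hold for a lift of $P$ to a covering space.

When we work with lines, we use the following setup. Take a model from Proposition \ref{prop:good} with $d=1$ and $L=2$, take $n$ large, and take an $n$-admissible $J$ that is standard near $L_\infty$. Let $s_*$ divide $S'$ into two halves of equal measure. Fix $p_\infty\in L_\infty$. For $x\in\{\tH=s_*\}$, let $\cC^x$ be the line through $x$ and $p_\infty$. It has good levels on both sides of $s_*$.

Choose $a_0>0$ with $2a_0\le|A_j|$ for all $j$.

\begin{lemma}\label{lem:lines}
For sufficiently small $\ve$, each connected piece $P$ of a line $\cC^x$ is planar and has the following properties.
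\begin{enumerate}[\em (i)]
\item The boundary loops of $P$ have total length at most $2/a_0$.
\item With one exception, each loop $\beta\subset\partial P\cap\U_j$, given the boundary orientation, has $A_j\int_\beta\sigma<0$.
\item $\F_j(z_P)\ge0$ for all active $j$.
\item If $P$ meets $\{\psi_j'>0\}$ and $\int_P\tau_j=0$, then $P\subset\{\psi_j'>0\}$.
\end{enumerate}
Statements (iii) and (iv) also hold for lifts of $P$ to $\widehat Y$.
\end{lemma}

\begin{proof}
The line meets $L_\infty$ only at $p_\infty$. So $P$ is a compact domain in the plane $\cC^x\setminus\{p_\infty\}$, which has area one and on which $\Omega=d\lambda$. The outer boundary loop has action in $(0,1)$. The other loops bound disjoint disks, and their actions are the negatives of the areas of these disks. Now (i) and (ii) follow from Definition \ref{def:good}(ii).

By \eqref{eq:positive}, \eqref{eq:monotone}, and (i), we have $\F_j(z_P)\ge-C\ve$. Since $|m_j(z_P)|\le2/a_0$, the number $\F_j(z_P)$ lies in a fixed discrete set. This proves (iii).

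In (iv), $P$ is tangent to $\nu$ and $R$ wherever $\psi_j'>0$, so $\rho$ is locally constant there. A component of $P\cap\{\psi_j'>0\}$ is therefore both open and closed in $P$.
\end{proof}

\section{The action and knot filtrations}\label{s:action}

This section contains the proof of Proposition \ref{prop:action}. In \S\ref{ss:inflation} we deform $\Omega$ using linking forms and pack the result with balls. We draw the conclusions in \S\ref{ss:comparison}.

\subsection{Inflation and ball packing}\label{ss:inflation}

A class $z$ is dual to a closed $1$-form on $M$, which we may take to be $m_j(z)\alpha_j+\F_j(z)\,d\vartheta$ near $T_j$. Pull it back to the product neighborhood, and extend it over each active $\U_j$ by
\[
m_j(z)\,\psi_j\alpha_j+\F_j(z)\,d\vartheta.
\]
Call the result $\eta_z$. We choose it to depend linearly on $z$. Outside the rigid tubes it does not depend on the model. We have $d\eta_z=\sum m_j(z)\tau_j$, and at a good level
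\begin{equation}\label{eq:eta}
\int_{\cC_s}\eta_z=\sum_j\Big(\F_j(z)\,\ell(\cC_s\cap\U_j)+m_j(z)\int_{\cC_s\cap\U_j}\psi_j\alpha_j\Big).
\end{equation}

Write $B^4(b)=\{\pi|x|^2<b\}\subset\mathbb{C}^2$, so that $\int_{B^4(b)}\Omega^2=b^2$.

\begin{lemma}\label{lem:points}
Let $k\ge1$ and $\kappa<1$. The ball $B^4(b)$ contains $k(k+1)/2$ points such that every closed analytic curve in $B^4(b)$ through these points has area at least $\kappa kb$.
\end{lemma}

\begin{proof}
Choose $k(k+1)/2$ points in $\mathbb{C}^2$ that lie on no algebraic curve of degree less than $k$. By scaling, it suffices to show that they work for large $b$. Suppose not. By Lelong's monotonicity formula, there are curves through these points, in larger and larger balls, whose area in each smaller ball $B^4(b')$ is at most $\kappa kb'$. By Bishop's theorem, a subsequence converges to an entire curve through the points with the same bound. By Stoll's theorem, the limit is algebraic of degree less than $k$, which is a contradiction. For these three results see \cite{chirka}.
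\end{proof}

\begin{lemma}\label{lem:inflate}
Let $z\in H_2(M,\partial M;\R)$.
\begin{enumerate}[\em (i)]
\item There is $t>0$ with the following property. For every $\ve$-model with $\ve$ small, and every $n$, there is an $n$-admissible $J$ such that
\[
\int_{\cC_s}\eta_z\ge-d/t
\]
for all $d$, all curves of degree $d$, and all regular $s\in[-e,e]$.
\item If $\A(z)>0$, there are $t>0$ and $d$ with the following property. For every $\ve$-model with $\ve$ small, and every $n$, there are an $n$-admissible $J$ and a curve of degree $d$ such that
\[
\int_{\cC_s}\eta_z\ge1/t
\]
for all regular $s\in[-e,e]$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: Two symplectic forms.} Write $z=z^+-z^-$ with all $m_j(z^\pm)\ge0$, by taking $z^-$ to be a large multiple of $z^0$. Let $\chi(q)$ be a cutoff supported in $|q|<q_1$, equal to $1$ near $0$, and monotone on each side of $0$. Put
\[
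\Omega^\pm=\Omega+t\,d(\chi\eta_{z^\pm}).
\]
Abbreviating $\eta=\eta_{z^\pm}$, we have $d\eta\wedge d\eta=0$, and so
\[
(\Omega^\pm)^2=\Omega^2+2t\,d\chi\wedge\eta\wedge\Omega+2t\chi\,d\eta\wedge\Omega+2t^2\chi\,d\chi\wedge\eta\wedge d\eta.
\]
In $\U_j$ we have $q=E-A_j+K_0$ with $K_0=O(|\zeta|^2)$, so $\partial_\rho q$ is bounded. Hence the second term is $O(t)\,\Omega^2$, uniformly in the model. The third term equals $t\chi m_j\psi_j'\,\Omega^2\ge0$. The fourth is $O(t)$ times the third, because $\eta\wedge d\eta=\F_j\,d\vartheta\wedge d\eta$. So $\Omega^\pm$ is symplectic for all $t\le t_0$, where $t_0$ does not depend on the model.

\step{2: Proof of (i).} For small $\ve$ we have $\chi=1$ on $Z$. By \eqref{eq:positive}, both forms $\Omega^\pm$ then tame $J_n$.

We use the following result of Massot, Niederkr\"uger, and Wendl \cite{MNW}. If the segment between two linear symplectic forms consists of symplectic forms, then the space of complex structures tamed by both is nonempty and contractible. It follows that $J_n$ extends to an $n$-admissible $J$ that is also tamed by $\Omega^+$ on the lower side of $Z$, and by $\Omega^-$ on the upper side. By Stokes' theorem,
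\begin{equation}\label{eq:stokes}
d+t\int_{\cC_s}\eta_z=\int_{\cC\text{ below }s}\Omega^++\int_{\cC\text{ above }s}\Omega^-.
\end{equation}
Both integrands on the right are nonnegative, which proves (i).

\step{3: The volume.} Let $W$ be the complement in $\CP^2$ of $Y$ and of the active tubes $\{|\zeta|\le t^{2/3}\}$. Let $\Omega^\flat$ be the form on $W$ that equals $\Omega^+$ on the lower side of $Y$ and $\Omega^-$ on the upper side. For small $\ve$ it does not depend on the model. It equals $\Omega+t\,d\chi\wedge\eta_{z^\pm}$, so it is $O(t^{1/3})$-close to $\Omega$.

Let $\eta^\circ$ be the closed singular form obtained from $\eta_{z^\pm}$ by replacing each $\psi_j$ with $1$. Stokes' theorem gives
\[
\int_{\{q\}\times Y}\eta^\circ\wedge d\lambda=\sum_jm_j(z^\pm)\,\A(\{q\}\times\gamma_j)=\A(z^\pm)+O(q).
\]
Consequently
\[
\int_W(\Omega^\flat)^2=1+2t\big(\A(z)+O(q_1)\big)+O(t^{4/3}).
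\]
If $\A(z)>0$, we choose first $q_1$ and then $t$ so that this exceeds $1$.

\step{4: Proof of (ii).} Each point of $W$ has a Darboux chart for $\Omega^\flat$ whose differential at that point is nearly unitary for the Fubini--Study structure. On small balls in such a chart, the standard complex structure is tamed by $\Omega$ as well. By Vitali's covering theorem, finitely many disjoint such balls, of capacities $b_i$ and with disjoint closures in $W$, satisfy $V=\sum b_i^2>1$.

Choose $V_1$ with $\sqrt V<V_1<V$, choose $\kappa<1$ with $\kappa V>V_1$, and put $k_i=\lfloor db_i/V_1\rfloor$. For large $d$,
\[
\sum_i\frac{k_i(k_i+1)}2\le\frac{d(d+3)}2,\qquad\kappa\sum_ik_ib_i\ge d+1.
\]
For small $\ve$ the balls miss $Z$. In Step 2 we may then also require $J$ to be standard on them. Take a curve of degree $d$ through the points that Lemma \ref{lem:points} provides in each ball. The right side of \eqref{eq:stokes} is then at least $d+1$.
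\end{proof}

\subsection{Comparing the filtrations}\label{ss:comparison}

\begin{proof}[Proof of Proposition \ref{prop:action}]
\textbf{Step 1: A special case of (ii).} Suppose that all $\F_j(z)\ge0$, and that $\F_j(z)>0$ whenever $c_j\notin\Q$ and $m_j(z)\ne0$. We claim that $\A(z)\ge0$.

Otherwise, apply Lemma \ref{lem:inflate}(ii) to $-z$ to obtain $t$ and $d$. Then apply Proposition \ref{prop:good} with this $d$ and a small $\ve$. We get a good slice with $\int_{\cC_s}\eta_z\le-1/t$. But \eqref{eq:eta} and Definition \ref{def:good}(iii),(iv) give $\int_{\cC_s}\eta_z\ge-C\ve$. This is a contradiction for small $\ve$.

\step{2: Proof of (i).} Suppose that $z^*$ does not exist. By Gordan's alternative, there is a nonzero vector $b$ with nonnegative entries such that $\sum b_j\F_j=0$ identically.

Suppose first that $b_j>0$ for some $j$ with $c_j\notin\Q$. Choose $x\in\{\tH=s_*\}$ with $\psi_j'(x)>0$, and let $P$ be a connected piece of $\cC^x$ containing $x$. By Lemma \ref{lem:lines}(iii), $\F_j(z_P)=0$.

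A boundary loop $\beta\subset\U_j$ on which $\psi_j=1$ would have an integer winding number within $\ve\ell(\beta)$ of $c_j\ell(\beta)$. Since $1\le\ell(\beta)\le2/a_0$, this is impossible for small $\ve$. Hence $\psi_j=0$ on $\partial P\cap\U_j$, and \eqref{eq:monotone} gives $\int_P\tau_j=0$. By Lemma \ref{lem:lines}(iv), $P$ lies in $\{\psi_j'>0\}$. This is absurd, because $\partial P$ is nonempty and avoids that set.

So $b$ is supported on orbits with $c_j\in\Q$. The conditions on such vectors are rational, so we may assume that $b$ is rational. Testing on classes from $H_2(Y)$ shows that $\sum b_j\gamma_j$ is nullhomologous. Thus $b=m(z)$ for some $z$.

By \eqref{eq:isotropy}, $\F(z)$ annihilates every nullhomologous combination. It is therefore equal to $\F(z')$ for some $z'$ coming from $H_2(Y;\R)$. Step 1 applies to both $\pm(z-z')$, and gives $\sum b_jA_j=0$. This contradicts Lemma \ref{lem:sard}.

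\step{3: Proof of (ii).} Apply Step 1 to $z+\kappa z^*$, and let $\kappa$ decrease to zero.
\end{proof}

\section{Curves of high degree and of degree one}\label{s:curves}

It remains to prove Propositions \ref{prop:small} and \ref{prop:split}. The first uses curves of high degree, and the second uses lines.

\subsection{Classes with small linking}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Throughout, $C$ denotes constants independent of $d$, $\ve$, and $n$.

\step{1: A curve with many steps.} Fix a large $d$, put $N=\lfloor d^2/2\rfloor$, and let $\ve\le d^{-2}$. Take a model from Proposition \ref{prop:good} with $L=2N+1$, and take $n$ large. Take $J$ from Lemma \ref{lem:inflate}(i), applied to $-z^*$.

Divide $[-e,e]$ into consecutive intervals $I_0,\dots,I_{2N}$ that meet $S'$ in equal measure. For $1\le i\le N$, choose a point $x_i$ outside all the $\U_j$, with $\tH(x_i)$ the midpoint of $I_{2i-1}$. Let $\cC$ be a curve of degree $d$ through these points, and choose good levels $s_i\in I_{2i}$. Let $P_i$ be the whole part of $\cC$ between $s_{i-1}$ and $s_i$.

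At each good level, $\int_{\cC_s}\eta_{z^*}\le Cd$. Since every $\F_j(z^*)$ is positive, \eqref{eq:eta} gives
\begin{equation}\label{eq:length}
\ell(\cC_{s_i})\le Cd.
\end{equation}

\step{2: Choosing a step.} By Stokes' theorem, \eqref{eq:eta}, and \eqref{eq:length},
\[
\sum_i\sum_jm_j(z^0)\int_{P_i}\tau_j=\int_{\cC_{s_N}}\eta_{z^0}-\int_{\cC_{s_0}}\eta_{z^0}\le Cd.
\]
Every term on the left is nonnegative.

The domain of $\cC$ has $-\chi\le d^2$, and it has at most $d$ components. Cut it along all the slices $\cC_{s_i}$. A resulting disk inside some $P_i$ has area equal to the action of its boundary, which is at least $a_0$. So there are at most $d/a_0$ such disks. The other disks are bounded by loops of $\cC_{s_0}$ or $\cC_{s_N}$, so there are at most $Cd$ of them. Hence $\sum_i\chi_-(P_i)\le d^2+Cd$.

It follows that some $P=P_i$ satisfies
\[
\chi_-(P)\le C,\qquad\int_P\tau_j\le C/d\quad\text{for all active }j.
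\]
By \eqref{eq:monotone} and \eqref{eq:length}, $|\F_j(z_P)|\le C/d$.

\step{3: The Thurston norm.} Let $\U$ be the union of the active $\U_j$, and $\Gamma$ the union of the active $\Gamma_j$. After changing the radii slightly, we may assume that $P$ is transverse to $\partial\U$. Form $P'$ from $P$ by removing those components of $P\cap\U$ that meet $\Gamma$ or $\partial P$. The projection of $P'$ to $Y$ misses the active orbits and has boundary in $\partial M$. Retracted into $M$, it represents $z_P$.

Suppose that a loop of $\partial P'$ bounds a disk $\Delta$ in $P$. The intersection number of $\Delta$ with $\Gamma_j$ is $\int_\Delta\tau_j\le\int_P\tau_j<1$. By positivity of intersections, $\Delta$ misses $\Gamma$. It therefore contains no removed component, and so it is a component of $P'$.

Thus the components of $P'$ that are not disks have boundary loops that bound no disks in $P$. This implies $\chi_-(P')\le\chi_-(P)$. By Gabai's theorem, $\|z_P\|\le C$.

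\step{4: The linking is not zero.} We claim that, for fixed $d$, all $\F(z_{P_i})$ are nonzero once $\ve$ is small. Suppose instead that $\F(z_{P_i})=0$ along a sequence $\ve\to0$. Proposition \ref{prop:action}(ii), applied to $\pm z_{P_i}$, gives $\A(z_{P_i})=0$. By Definition \ref{def:good}(ii) and \eqref{eq:length}, the area of $P_i$ is at most $C\ve d$.

The piece $P_i$ contains $x_i$. So there is a first level $s'\in(s_{i-1},\tH(x_i)]$ at which it has a point outside the interiors of all the $\U_j$. Choose a regular level $s\in[s_{i-1},s')$ within $1/n$ of $s'$. Between $s_{i-1}$ and $s$, the curve lies in a region where $d\sigma=0$. Hence $\ell(\cC_s)=\ell(\cC_{s_{i-1}})\le Cd$.

For large $n$, the window about $s$ is covered by the window about $s_{i-1}$ and the levels of $P_i$. The area of $\cC$ in it therefore tends to zero. Lemma \ref{lem:far}, in situation (b), now gives a closed orbit on $Y$ that covers none of $\gamma_1,\dots,\gamma_r$. This is a contradiction, and the claim follows.

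Taking $z_d=z_P$ completes the proof.
\end{proof}

\subsection{The orbits do not split}

\begin{proof}[Proof of Proposition \ref{prop:split}]
Suppose that $\widehat Y$ has a splitting. We use the lines of \S\ref{ss:pieces}. A connected piece of a line is planar, and its boundary loops lie in active tubes. It therefore lifts to the cover of $Z$ determined by $\widehat Y$.

\step{1: Each lifted connected piece has all its boundary in one family.} Let $z$ be the class of the lifted piece. Let $F$ be the family that does not contain the exceptional loop of Lemma \ref{lem:lines}(ii).

The class $z_F$ has the same values $m_j$ and $\F_j$ as $z$ on $F$, and has the values zero on the other family. By Lemma \ref{lem:lines}(iii), its image in $H_2(M,\partial M;\R)$ has all $\F_j\ge0$. If the piece had a boundary loop in $F$, then this image would have negative action, by Lemma \ref{lem:lines}(ii). This is excluded by Proposition \ref{prop:action}(ii).

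\step{2: The type of a point.} Let $\hat x$ lie over $x\in\{\tH=s_*\}$. Choose good levels for $\cC^x$ below and above $s_*$. Let $P$ be the lift through $\hat x$ of the connected piece containing $x$. The \emph{type} of $\hat x$ is the family that contains $\partial P$.

The type does not depend on the good levels. Indeed, given two choices, cut the line along all the levels involved. Each of the two pieces becomes a connected union of smaller pieces, and both unions include the small piece through $\hat x$. Step 1 applies to each smaller piece, and adjacent ones share a loop.

Good levels for $\cC^x$ remain good for nearby lines, and the piece through $x$ varies smoothly. So the type is locally constant. Since $\widehat Y$ is connected, it is constant.

\step{3: Both types occur.} Let $F$ be either family, choose a lifted orbit $j\in F$, and choose $\hat x$ with $\psi_j'(\hat x)>0$. Suppose that the type of $\hat x$ is not $F$, and let $z$ be the class of $P$. Then $m(z_F)=0$.

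Apply \eqref{eq:isotropy} in $\widehat M$ to $z_F$ and to the preimage of $z^0$. It shows that a combination of the numbers $\F_i(z)$, $i\in F$, with positive coefficients is zero. These numbers are nonnegative, so $\F_j(z)=0$.

Since $P$ has no boundary in the tube of $j$, \eqref{eq:monotone} gives $\int_P\tau_j=0$. By Lemma \ref{lem:lines}(iv), $P$ lies in that tube. Its nonempty boundary then lies there too, which is a contradiction.

So $\hat x$ has type $F$. Both types therefore occur, contrary to Step 2.
\end{proof}

\end{document}
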